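# Power savings for modular forms of irregular weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of Hilbert cusp forms of weight $(k,1,\dots,1)$ and fixed level, over a totally real field other than $\mathbb Q$, has dimension bounded independently of $k$. We also prove that the space of genus two Siegel cusp forms of weight $\mathrm{Sym}^j\otimes\det^2$ and fixed level has dimension $O(j^2)$. Both bounds are sharp. They are cases of a theorem that saves a full power of the weight for holomorphic limits of discrete series on $\mathrm{Sp}_{2g}$ over any totally real field.

## 1. Introduction

### The problem and earlier work

Riemann–Roch and the trace formula compute dimensions of spaces of holomorphic cusp forms of sufficiently regular weight. Both fail when an archimedean component is a limit of discrete series. There are two basic examples in which the weight can still grow.

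* **Hilbert forms of partial weight one.** Non-CM examples were first found by Moy and Specter [MS]. In weight $(k,1,\dots,1)$ the trivial bound for the dimension is $O(k)$.
* **Genus two Siegel forms of weight $\mathrm{Sym}^j\otimes\det^2$.** The trivial bound is $O(j^3)$. Cléry and van der Geer [CG] conjecture that at level $2$ these spaces are spanned by Yoshida lifts, which predicts growth of order $j^2$.

For multiplicities of this kind, purely analytic methods save at most a power of a logarithm (see the introduction of [Ma]). The known power savings have two sources. Duke [Du] and Michel–Venkatesh [MV] treat classical weight one in the level aspect, using that the Galois representations have finite image. Calegari–Emerton [CE] in the level aspect, and Marshall [Ma], Hu [Hu] and Fu [Fu] in the weight aspect, use completed Betti cohomology. In particular, Fu obtained the sharp bound for Bianchi forms.

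The forms above are neither of Artin type nor cohomological. To my knowledge, no power saving in the weight was known for them.

### Results

Let $F$ be totally real of degree $d$, with set of real embeddings $\Sigma$. Let $\Gamma\subset\mathrm{Sp}_{2g}(F)$ be a congruence subgroup. Implied constants may depend on $\Gamma$.

**Theorem 1.** *Let $g=1$ and $d\ge2$. Then*
$$\dim S_{(k,1,\dots,1)}(\Gamma)=O(1).$$
*More generally, for all weights $(k_\tau)\in\mathbb Z_{\ge1}^\Sigma$ with some but not all entries equal to $1$,*
$$\dim S_{(k_\tau)}(\Gamma)\ll \frac{\prod_\tau k_\tau}{\min\{k_\tau:k_\tau>1\}}.$$

**Theorem 2.** *Let $F=\mathbb Q$ and $g\geq 2$. Then $\dim S_{\mathrm{Sym}^j\otimes\det^g}(\Gamma)\ll j^{2g-2}$ for $j\ge1$.*

For $g=2$ this is sharp. At level $2$ and for large even $j$, Yoshida lifts span a space of dimension $\gg j^2$ [CG, Theorem 1.1]. So the order of growth predicted by Cléry and van der Geer is correct.

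The first bound of Theorem 1 is also sharp. A CM quadratic extension of $F$ has an unramified Hecke character of infinity type $(z_1/\bar z_1)^w$ for some $w>0$. Its powers give cusp forms of fixed level and weights $(2nw+1,1,\dots,1)$.

**Corollary.** *For $d\ge2$ and a fixed level, the Hilbert newforms of weight $(k,1,\dots,1)$ with $k$ odd have Hecke fields of degree bounded independently of $k$.*

Indeed, Theorem 1 bounds the number of these newforms for each $k$. They are permuted by the automorphisms of $\mathbb C$ fixing the Galois closure of $F$ [Sh, §§1–2].

To state the general result, call $\kappa=(\kappa_\tau)_{\tau\in\Sigma}$ a *weight* if each $\kappa_\tau$ is a sequence of integers $\kappa_{\tau,1}\ge\dots\ge\kappa_{\tau,g}\ge0$. We put $\kappa_{\tau,g+1}=0$. Let $\rho_\kappa$ be the representation of $\mathrm{GL}_g(\mathbb C)^\Sigma$ with highest weight $\kappa$. Let $S_\kappa(\Gamma)$ be the space of holomorphic cusp forms with automorphy factor $\rho_\kappa(CZ+D)$. The discrete series condition at $\tau$ is $\kappa_{\tau,g}>g$, and the limit case is $\kappa_{\tau,g}=g$.

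Fix weights $\mu$ and $\lambda\neq0$, and put $I=\{\tau:\lambda_\tau\ne0\}$. For $\mathbf k\in\mathbb Z_{\ge1}^I$ define $\kappa(\mathbf k)$ by
$$\kappa(\mathbf k)_\tau=\mu_\tau+k_\tau\lambda_\tau\quad(\tau\in I),\qquad \kappa(\mathbf k)_\tau=\mu_\tau\quad(\tau\notin I).$$
If $\lambda_\tau$ has $s$ zero entries and its nonzero values have multiplicities $n_1,n_2,\dots$, put
$$N_\tau=g^2-s^2-\sum_j\binom{n_j}{2}.$$
This is the dimension of the partial flag variety of $\mathrm{Sp}_{2g}$ attached to $\lambda_\tau$. Finally put $\Delta(\mathbf k)=\prod_{\tau\in I}k_\tau^{N_\tau}$ and $k_{\min}=\min_{\tau\in I}k_\tau$. The trivial bound is $O(\Delta(\mathbf k))$.

**Theorem 3.** *Suppose that $\lambda_{\tau_0,g}=0$ and $\mu_{\tau_0,g}\le g$ for some $\tau_0\in\Sigma$. Then*
$$\dim S_{\kappa(\mathbf k)}(\Gamma)\ll_{\Gamma,\lambda,\mu}\Delta(\mathbf k)/k_{\min}.$$

Theorem 1 follows by taking $g=1$, $\mu_\tau=1$ and $\lambda_\tau\in\{0,1\}$. Theorem 2 follows by taking $\mu=(g,\dots,g)$ and $\lambda=(1,0,\dots,0)$, for which $N=2g-1$.

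The main step is a theorem in algebraic geometry. Let $E/\mathbb Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. Call a line bundle on a projective $E$-variety *residually semiample* if it extends to a line bundle on some flat projective $\mathcal O$-model, with semiample restriction to the special fibre. The bundle itself need not be semiample.

**Theorem 4.** *Let $Y$ be an integral projective $E$-variety and $\mathcal F$ a coherent sheaf on $Y$. Let $L_1,\dots,L_r$ be residually semiample line bundles, and let $N_a\geq 0$ be integers such that $c_1(L_a)^{N_a+1}$ is numerically trivial. Put $L^{\mathbf k}=\bigotimes L_a^{k_a}$ and $\Delta(\mathbf k)=\prod k_a^{N_a}$. For each $i$ there is a function $c:\mathbb Z_{\ge1}^r\to\mathbb Q$ with finite image such that*
$$h^i(Y,\mathcal F\otimes L^{\mathbf k})=c(\mathbf k)\Delta(\mathbf k)+O\big(\Delta(\mathbf k)/k_{\min}\big).$$

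Thus a bound $o(\Delta)$ automatically improves by a full power. We prove Theorem 4 in §§2–3, apply it to modular varieties in §4, and prove the required $o(\Delta)$ bound in §5. The constants are not effective, and we do not address the level aspect.

### Method

The starting point is an idea of Dimitrov and Hsu [DH]. They let some weights vary $p$-adically while the others stay classical, weight one being allowed. Since $H^0$ is not known to interpolate, they interpolate a whole Čech complex built from the Hodge–Tate period map.

We interpolate such a complex on the entire compactified variety, using Hodge–Tate coordinates modulo $p$ as in [Sc, PS]. Functions on weight space are replaced by a ring of $p$-adic differential operators with the weight variables in its centre. Properness replaces compactness of $U_p$, so no slope condition appears.

Differential operators along the Hodge–Tate flag variety come from work of Pan [Pa]. Section 2 is an analogue of Fu's estimate for completed enveloping algebras [Fu], with Noetherian induction replacing his genericity theorem. Section 5 adapts the method of DeGeorge and Wallach [DW].

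## 2. Ranks of $p$-adic differential operators

Fix $N_1,\dots,N_r$ and variables $t=(t_{a,j})$, with $1\le a\le r$ and $1\le j\le N_a$. For $\mathbf n\in\mathbb Z^r$, let $V_{\mathbf n}\subset E[t]$ be the space of polynomials of degree at most $n_a$ in the $a$-th group of variables. We set $V_{\mathbf n}=0$ if some $n_a<0$.

Write $\mathcal E(\mathbf k)=\Delta(\mathbf k)/k_{\min}$. For fixed $\mathbf d\in\mathbb Z^r$,
$$\dim V_{\mathbf k+\mathbf d}=\frac{\Delta(\mathbf k)}{\prod_a N_a!}+O(\mathcal E(\mathbf k)).\tag{1}$$

Let $W_E$ be the completed Weyl algebra of series $\sum c_{\alpha\beta}t^\alpha\partial^\beta$ with $c_{\alpha\beta}\in E$ tending to $0$. It acts on the Tate algebra $E\langle t\rangle$. It is a domain, because its unit ball reduces to the Weyl algebra over $\mathbb F$, which is a domain.

Let $T=E\langle z_1,\dots,z_r\rangle$, and let $B$ be the ring defined in the same way with central coefficients in $T$. Its unit ball is $\varpi$-adically complete and reduces to the Weyl algebra over $\mathbb F[z]$. Hence $B$ is left and right Noetherian. For $\delta\in B$ and $\mathbf k\in\mathbb Z^r$, let $\delta(\mathbf k)\in W_E$ be the specialization at $z=\mathbf k$.

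**Lemma 2.1.** *For each $\delta\in B$ there is $\mathbf b=(b,\dots,b)$ such that, whenever $\delta(\mathbf k)\ne0$,*
$$\dim\{u\in V_{\mathbf n}:\delta(\mathbf k)u=0\}\le\dim V_{\mathbf n}-\dim V_{\mathbf n-\mathbf b}\qquad\text{for all }\mathbf n.$$

*Proof.* Write $\delta=\sum f_{\alpha\beta}t^\alpha\partial^\beta$. Finitely many coefficients $f_1,\dots,f_l$ generate the ideal of all the coefficients. Ideals of $T$ are closed, so the open mapping theorem gives $f_{\alpha\beta}=\sum_j u_{\alpha\beta j}f_j$ with $\|u_{\alpha\beta j}\|\ll\|f_{\alpha\beta}\|$. Hence there is $b$ such that
$$|f_{\alpha\beta}(\mathbf k)|\le\tfrac12\max_j|f_j(\mathbf k)|\qquad\text{for all }\mathbf k\text{ and all }|\beta|>b.$$

Suppose $\delta(\mathbf k)\ne0$, and rescale it to an operator $\delta_0=\sum a_\beta(t)\partial^\beta$ of norm $1$. Its reduction modulo $\varpi$ has order at most $b$. Order multi-indices by total degree and then lexicographically. Let $\beta_0$ be the largest index with $\bar a_{\beta_0}\neq0$. For each $\gamma$ write
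$$\partial^\gamma\delta_0=\sum_\beta a_{\gamma\beta}(t)\partial^\beta,\qquad a_{\gamma\beta}\in\mathcal O\langle t\rangle.$$
By the Leibniz rule, $\bar a_{\gamma,\gamma+\beta_0}=\bar a_{\beta_0}$, and $\bar a_{\gamma\beta}=0$ for $\beta>\gamma+\beta_0$.

Let $\Lambda$ and $\Lambda'$ be the sets of exponents of monomials in $V_{\mathbf n}$ and $V_{\mathbf n-\mathbf b}$. Consider the matrix $A=(a_{\gamma\beta})_{\gamma\in\Lambda',\beta\in\Lambda}$. Its columns indexed by $\Lambda'+\beta_0$ form a square matrix that is triangular modulo $\varpi$, with nonzero diagonal. So $A$ has rank $|\Lambda'|$ over $\operatorname{Frac}E\langle t\rangle$.

If $u\in V_{\mathbf n}$ and $\delta_0u=0$, then $(\partial^\beta u)_{\beta\in\Lambda}$ lies in $\ker A$, because $\partial^\beta u=0$ for $\beta\notin\Lambda$. The matrix $(\partial^\beta t^\alpha)_{\alpha,\beta\in\Lambda}$ is triangular with diagonal entries $\alpha!\neq0$. Therefore $E$-independent solutions $u$ give vectors that are independent over $\operatorname{Frac}E\langle t\rangle$. There are at most $|\Lambda|-|\Lambda'|$ of them. ∎

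**Proposition 2.2.** *Let $\Phi$ be an $m\times n$ matrix over $B$. Suppose there are fixed $\mathbf d_u,\mathbf d'_v\in\mathbb Z^r$ such that, for every $\mathbf k\in\mathbb Z^r_{\ge1}$, the matrix $\Phi(\mathbf k)$ restricts to a map*
$$\Phi_{\mathbf k}:\bigoplus_{u=1}^nV_{\mathbf k+\mathbf d_u}\longrightarrow\bigoplus_{v=1}^mV_{\mathbf k+\mathbf d'_v}.$$
*Then $\operatorname{rank}\Phi_{\mathbf k}=c(\mathbf k)\dim V_{\mathbf k}+O(\mathcal E(\mathbf k))$ with $c(\mathbf k)\in\{0,\dots,n\}$.*

*Proof.* We show, for every ideal $\mathfrak q\subset T$, that the estimate holds uniformly over those $\mathbf k$ at which $\mathfrak q$ vanishes. By Noetherian induction we may assume this for all strictly larger ideals. Passing to minimal primes, we may assume that $\mathfrak q$ is prime.

Let $B'$ be the quotient of $B$ by the ideal of series with all coefficients in $\mathfrak q$. We claim that $B'$ is a domain. Given two nonzero elements, choose from each a coefficient outside $\mathfrak q$. Since $T$ is Jacobson, some maximal ideal $\mathfrak m\supset\mathfrak q$ contains neither coefficient. Both elements then have nonzero image in the domain $W_{T/\mathfrak m}$, so their product is nonzero.

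As a Noetherian domain, $B'$ has a skew field of fractions. Let $c$ be the rank of $\Phi$ over it. Row reduction, followed by clearing left denominators, gives matrices $A,A'$ over $B'$ and nonzero $\delta,\delta'\in B'$ such that, after permuting coordinates,
$$A\Phi=(\delta\,1_c\mid *),\qquad A'=(\delta'\,1_{m-c}\mid *),\qquad A'\Phi=0.$$

Suppose that $\mathfrak q$ vanishes at $\mathbf k$ and that $\delta(\mathbf k),\delta'(\mathbf k)\neq0$. Project $\ker\Phi_{\mathbf k}$ to its last $n-c$ coordinates. On the kernel of this projection, each of the first $c$ coordinates is killed by $\delta(\mathbf k)$. Lemma 2.1, applied to a lift of $\delta$, and (1) give
$$\dim\ker\Phi_{\mathbf k}\le(n-c)\dim V_{\mathbf k}+O(\mathcal E(\mathbf k)).$$
The image of $\Phi_{\mathbf k}$ is killed by $A'(\mathbf k)$, so the same argument gives
$$\operatorname{rank}\Phi_{\mathbf k}\le c\dim V_{\mathbf k}+O(\mathcal E(\mathbf k)).$$
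These two inequalities and rank–nullity prove the estimate for such $\mathbf k$.

The remaining $\mathbf k$ are zeros of $\mathfrak q+(ff')$, where $f,f'\notin\mathfrak q$ are coefficients of lifts of $\delta,\delta'$. They are covered by the induction hypothesis. ∎

## 3. Proof of Theorem 4

A bar denotes reduction modulo $\varpi$.

### Step 1. Approximate homogeneous coordinates

Take the closure of $Y$ in a product of models, one for each $L_a$. This gives a single flat projective model $\mathcal Y$, with extensions $\mathcal L_a$ that are semiample on $\bar{\mathcal Y}$.

A power of $\bar{\mathcal L}_a$ defines a morphism from $\bar{\mathcal Y}$ to a projective space. Its image has dimension at most $N_a$. Otherwise, for $\mathcal H$ ample on $\mathcal Y$, the number $\mathcal L_a^{N_a+1}\cdot\mathcal H^{\dim Y-N_a-1}$ would be positive on one component of $\bar{\mathcal Y}$ and nonnegative on the others. By flatness it would be positive on $Y$, contrary to hypothesis.

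By graded Noether normalization, some power of $\bar{\mathcal L}_a$ is therefore generated by $N_a+1$ global sections. Lift these sections on the members of a finite affine cover $(U_i)$ of $\mathcal Y$. Sections congruent modulo $\varpi$ have $p^l$-th powers congruent modulo $\varpi^{l+1}$. So, for some $e\ge1$, we obtain sections
$$s^{(i)}_{a,j}\in\mathcal L_a^e(U_i),\qquad 0\le j\le N_a,$$
which agree modulo $p^2$ on overlaps and whose reductions generate $\bar{\mathcal L}_a^e$.

It suffices to prove the theorem for the bundles $L_a^e$ and each of the sheaves $\mathcal F\otimes L^{\mathbf b}$ with $-e<b_a\le0$. We therefore assume $e=1$. Extend $\mathcal F$ to an $\mathcal O$-flat coherent sheaf on $\mathcal Y$.

### Step 2. One Čech complex for all weights

Write $\nu=(a,j)$. Give $R=\mathcal O[x_\nu]$ the $\mathbb Z^r$-grading in which $x_{a,j}$ has degree the $a$-th basis vector. Write $\deg\beta=\deg x^\beta$ and $\partial_\nu=\partial/\partial x_\nu$.

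Let $\mathcal D=\bigoplus_{\mathbf d}\mathcal D_{\mathbf d}$, where $\mathcal D_{\mathbf d}$ consists of the series
$$\sum_{\deg\alpha-\deg\beta=\mathbf d}c_{\alpha\beta}x^\alpha\partial^\beta,\qquad c_{\alpha\beta}\in\mathcal O,\quad c_{\alpha\beta}\to0.$$
This is a graded ring. Its reduction $\bar{\mathcal D}$ is the Weyl algebra over $\mathbb F$, which is Noetherian. As a left module, $\mathcal D/\sum_\nu\mathcal D\partial_\nu=R$.

For an intersection $U$ of members of the cover, let $M_{\mathbf k}(U)$ be the $p$-adic completion of $(\mathcal F\otimes\mathcal L^{\mathbf k})(U)$ if all $k_a\geq0$, and $0$ otherwise. By formal GAGA, for $\mathbf k\ge0$ the alternating Čech complex $\check C(M_{\mathbf k})$ computes $H^*(\mathcal Y,\mathcal F\otimes\mathcal L^{\mathbf k})$. Put $M=\bigoplus M_{\mathbf k}$.

Introduce commuting variables $\xi_\nu$ and put
$$\widetilde M_{\mathbf k}(U)=\Big\{\sum_\beta m_\beta\xi^\beta:\ m_\beta\in M_{\mathbf k+\deg\beta}(U),\ m_\beta\to0\Big\}.$$
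If $U\subset U_i$, the formulas
$$m\cdot\partial_\nu=\xi_\nu m,\qquad m\cdot x_\nu=s^{(i)}_\nu m+\frac{\partial m}{\partial\xi_\nu}$$
respect the Weyl relations. By completeness they make $\widetilde M(U)=\bigoplus_{\mathbf k}\widetilde M_{\mathbf k}(U)$ a graded right $\mathcal D$-module. Call this the $i$-th action.

On $U_i\cap U_{i'}$ set
$$g_{ii'}=\exp\Big(\sum_\nu\big(s_\nu^{(i')}-s_\nu^{(i)}\big)\xi_\nu\Big).$$
The differences are divisible by $p^2$. So the coefficients of this series are integral and tend to zero, and $g_{ii'}\equiv1 \pmod p$. Multiplication by $g_{ii'}$ preserves degrees. By the product rule, it carries the $i'$-th action to the $i$-th. Also $g_{ii'}g_{i'i''}=g_{ii''}$.

Let $C$ be the alternating Čech complex twisted by this cocycle. Thus
$$C^n=\bigoplus_{i_0<\dots<i_n}\widetilde M(U_{i_0}\cap\dots\cap U_{i_n}),$$
where each summand has the $i_0$-th action, and the face omitting $i_0$ is multiplied by $g_{i_0i_1}$. This is a bounded complex of graded right $\mathcal D$-modules with three properties.

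1. Each $C^n_{\mathbf k}$ is $\varpi$-adically complete and torsion-free.
2. Setting $\xi=0$ gives an $\mathcal O$-linear chain map $\epsilon:C\to\check C(M)$ that kills every $C\partial_\nu$.
3. We have $\bar C=\check C(\bar M)\otimes_{\bar R}\bar{\mathcal D}$, where $x_\nu$ acts on $\bar M$ by the global section $\bar s_\nu$. The map $\bar\epsilon$ identifies $\bar C/\sum\bar C\partial_\nu$ with $\check C(\bar M)$.

Since the $\bar s_\nu$ generate, $\bar M$ is a quotient of $\bar{\mathcal F}\otimes_{\mathbb F}\bar R$. It thus defines a coherent sheaf on $\bar{\mathcal Y}\times\operatorname{Spec}\bar R$. By properness its cohomology is finitely generated over $\bar R$. As $\bar{\mathcal D}$ is free over $\bar R$, each $H^n(\bar C)$ is finitely generated over $\bar{\mathcal D}$.

### Step 3. A model of finite type

We use the following observation twice.

$(*)$ *If $K$ is a complex of complete torsion-free $\mathcal O$-modules and $H^n(\bar K)=0$, then $H^n(K)=0$.*

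Indeed, a cocycle can be written as $dy+\varpi z'$, and $z'$ is again a cocycle. Iterating and summing the resulting series proves $(*)$.

We now construct a bounded above complex $P$ of finite graded free right $\mathcal D$-modules, and a map $P\to C$ that is a quasi-isomorphism modulo $\varpi$. Start with $P^n=0$ for large $n$. Suppose that $P^{>n}\to C$ has been constructed, and that its cone $K$ satisfies $H^j(\bar K)=0$ for $j>n$.

By $(*)$ in each graded degree, $H^{n+1}(K)=0$. Hence $H^n(K)\to H^n(\bar K)$ is surjective. The target is finitely generated, by Step 2 and because $\bar{\mathcal D}$ is Noetherian. Choose finitely many homogeneous cocycles in $K^n=P^{n+1}\oplus C^n$ whose classes generate it, and let $P^n$ be free on them. Their two components define, up to sign, the maps $P^n\to P^{n+1}$ and $P^n\to C^n$. The reduction of the new cone has no cohomology in degrees $\geq n$, which completes the induction.

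Let $K$ now be the cone of $P\to C$. Then $\bar K$ is a bounded above acyclic complex of free $\mathbb F[\partial]$-modules, so $\bar K/\sum\bar K\partial_\nu$ is acyclic. By property 3, the map
$$P\otimes_{\mathcal D}R=P\big/\textstyle\sum P\partial_\nu\longrightarrow\check C(M)$$
induced by $\epsilon$ is a quasi-isomorphism modulo $\varpi$. By $(*)$ it is a quasi-isomorphism. Hence
$$H^i(Y,\mathcal F\otimes L^{\mathbf k})\cong H^i\big((P\otimes_{\mathcal D}R)_{\mathbf k}[1/p]\big).\tag{2}$$

### Step 4. Counting

The terms of the complex in (2) are finite sums of spaces $R_{\mathbf k+\mathbf d}[1/p]$, with shifts $\mathbf d$ independent of $\mathbf k$. The differentials are fixed matrices of homogeneous elements of $\mathcal D$.

Set $x_{a,0}=1$ and $x_{a,j}=t_{a,j}$ for $j\geq1$. This identifies $R_{\mathbf k+\mathbf d}[1/p]$ with $V_{\mathbf k+\mathbf d}$. By Euler's identity, $\partial_{a,0}$ acts on this space as
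$$k_a+d_a-\sum_{j\ge1}t_{a,j}\frac{\partial}{\partial t_{a,j}}.$$
Thus each monomial $x^\alpha\partial^\beta$ acts as the specialization at $z=\mathbf k$ of an element of the unit ball of $B$. Summing, each matrix entry acts as the specialization of an element of $B$.

Apply Proposition 2.2 to the two differentials adjacent to degree $i$. Together with (1), this proves Theorem 4. ∎

## 4. Application to modular varieties

Let $\bar A$ be a projective toroidal compactification of the Siegel modular variety of genus $h$ and full level $np^m$. Here $p$ is odd and $n\ge3$ is prime to $p$. Let $\omega$ be the Hodge bundle. We use the following result, which builds on [Sc].

**Theorem** (Pilloni–Stroh [PS, §1]). *For $m$ sufficiently large, $\bar A$ has a formal model carrying a locally free sheaf $\omega^{\mathrm{mod}}$ with generic fibre $\omega$, such that the Hodge–Tate map gives a surjection $\mathcal O^{\oplus2h}\to\omega^{\mathrm{mod}}/p$ of sheaves on the model. The model is a normalized admissible blow-up of the normalization in $\bar A$ of the level $n$ integral model.*

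This formal model is projective, so it and $\omega^{\mathrm{mod}}$ are algebraic by Grothendieck's existence theorem. Denote the algebraic model by $\mathcal A$.

**Lemma 4.1.** *Let $f:Y\to\bar A_E$ be a morphism from a projective $E$-variety. Every line bundle quotient $L$ of $f^*\omega^{\otimes l}$, with $l\geq1$, is residually semiample.*

*Proof.* Let $\mathcal P\to\mathcal A_{\mathcal O}$ be the projective bundle of line quotients of $(\omega^{\mathrm{mod}})^{\otimes l}$. Its tautological line bundle is globally generated on the special fibre, and $L$ is its pullback along a map $Y\to\mathcal P_E$. Take the closure of the graph of this map in the product of $\mathcal P$ with any projective model of $Y$. ∎

Theorem 3 for $\Gamma$ follows from Theorem 3 for any smaller congruence subgroup. From now on we take $\Gamma$ to be the principal congruence subgroup of $\mathrm{Sp}_{2g}(\mathcal O_F)$ of a sufficiently divisible level. In particular, $\Gamma$ is neat.

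**Proposition 4.2.** *For any $\lambda\neq0$ and $\mu$, there is a function $c$ with finite image such that*
$$\dim S_{\kappa(\mathbf k)}(\Gamma)=c(\mathbf k)\Delta(\mathbf k)+O(\Delta(\mathbf k)/k_{\min}).$$

*Proof.* We use standard facts on toroidal compactifications and canonical extensions [FC, H1, H2]. The trace form embeds $\mathrm{Sp}_{2g}(F)$ in $\mathrm{Sp}_{2gd}(\mathbb Q)$. This gives a map from the Hilbert–Siegel variety of level $\Gamma$ to $\bar A_{\mathbb C}$, with $h=gd$. The map extends to a suitable smooth projective toroidal compactification $\bar X$, with normal crossings boundary $Z$.

The pullback of $\omega$ is $\bigoplus_\tau\omega_\tau$, where $\omega_\tau$ is the canonical extension of the rank $g$ Hodge bundle at $\tau$. With $\mathbb S$ denoting Schur functors,
$$S_\kappa(\Gamma)=H^0\Big(\bar X,\big(\textstyle\bigotimes_\tau\mathbb S_{\kappa_\tau}\omega_\tau\big)(-Z)\Big).$$

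Let $\pi:Y\to\bar X$ be the fibre product of the full flag bundles of the $\omega_\tau$. Let $\mathcal Q_{\tau,i}$ be the tautological rank $i$ quotient of $\pi^*\omega_\tau$, and put
$$L(\kappa_\tau)=\bigotimes_{i=1}^g(\det\mathcal Q_{\tau,i})^{\kappa_{\tau,i}-\kappa_{\tau,i+1}}.$$
Set $L_\tau=L(\lambda_\tau)$ for $\tau\in I$, and $\mathcal F=\pi^*\mathcal O_{\bar X}(-Z)\otimes\bigotimes_\tau L(\mu_\tau)$. By the Borel–Weil theorem,
$$S_{\kappa(\mathbf k)}(\Gamma)=H^0(Y,\mathcal F\otimes L^{\mathbf k}).$$

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. All these objects descend to a finite extension $E$ of $\mathbb Q_p$. Each $L_\tau$ is a quotient of a tensor power of the pullback of $\omega$, so it is residually semiample by Lemma 4.1.

It remains to check that $c_1(L_\tau)^{N_\tau+1}=0$. The $\tau$-part of the canonically extended de Rham bundle is an extension of $\omega_\tau^\vee$ by $\omega_\tau$. It has a logarithmic connection with nilpotent residues, so its rational Chern classes vanish [EV, Appendix B]. The Chern roots $y_1,\dots,y_g\in H^2(Y(\mathbb C),\mathbb Q)$ of $\pi^*\omega_\tau$ therefore satisfy $\prod_i(1-y_i^2)=1$.

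These are exactly the relations in Borel's presentation of the rational cohomology of the full flag variety of $\mathrm{Sp}_{2g}$. In that ring, $\sum_i\lambda_{\tau,i}y_i$ is pulled back from a partial flag variety of dimension $N_\tau$, so its $(N_\tau+1)$-st power vanishes. Its image in the cohomology of $Y$ is $c_1(L_\tau)$. Theorem 4 now applies. ∎

## 5. The archimedean estimate

This section is independent of §§2–3 and reuses some letters.

**Proposition 5.1.** *Under the hypothesis of Theorem 3, $\dim S_{\kappa(\mathbf k)}(\Gamma)=o(\Delta(\mathbf k))$ as $\max_\tau k_\tau\to\infty$.*

Write $G=\prod_\tau G_\tau=\mathrm{Sp}_{2g}(\mathbb R)^\Sigma$, with Lie algebra $\mathfrak g=\bigoplus\mathfrak g_\tau$, and put $X=\Gamma\backslash G$. Abbreviate $\kappa=\kappa(\mathbf k)$, $\Delta=\Delta(\mathbf k)$ and $k=\max k_\tau$. Note that $k\le\Delta\le k^{dg^2}$.

### 5.1. Matrix coefficients

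We use the bounded model of the Siegel space. The elements of $G_\tau$ are then matrices
$$h=\begin{pmatrix}\bar D&\bar C\\ C&D\end{pmatrix},\qquad DD^*=1+CC^*,\quad D^*D=1+\bar C^*\bar C,\tag{3}$$
with automorphy factor $j(h,w)=Cw+D$. The stabilizer of $0$ is $K=\{C=0\}$. By (3), $D^{-1}$ is a contraction.

Give $\rho_\kappa$ a $K$-invariant inner product, and let $v$ be a unit highest weight vector. Let $m_i$ denote the upper left $i\times i$ minor. Put
$$\psi(h)=\langle\rho_\kappa(D)^{-1}v,v\rangle=\prod_{\tau,i}m_i(D_\tau^{-1})^{\kappa_{\tau,i}-\kappa_{\tau,i+1}}.\tag{4}$$
Every factor has absolute value at most $1$.

For $f\in S_\kappa(\Gamma)$ put $(f|x)(w)=\rho_\kappa(j(x,w))^{-1}f(xw)$ and $\phi_f(x)=\langle(f|x)(0),v\rangle$. Then $\phi_f$ is a cusp form on $X$, and
$$\int_X\phi_f(xh)\overline{\phi_f(x)}\,dx=\psi(h)\|\phi_f\|^2.\tag{5}$$

To see this, consider the holomorphic matrix-valued function $\Theta(w)=\int_X(f|x)(w)\,(f|x)(0)^*dx$. Translating $x$ by the centre of $K$ gives $\Theta(e^{i\theta}w)=\Theta(w)$, so $\Theta$ is constant. Translating by $K$ and using Schur's lemma shows that $\Theta$ is scalar. This gives (5). The scalar is positive if $f\neq0$, so $f\mapsto\phi_f$ is injective.

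Differentiating (5) twice at $h=1$ and using (4) gives, for each fixed $Y\in\mathfrak g$,
$$\|Y\phi_f\|\ll k\|\phi_f\|.\tag{6}$$

Let $\mathcal B_R\subset G$ be the compact set on which all eigenvalues of all the $C_\tau C_\tau^*$ are at most $R$.

**Lemma 5.2.** *There is $c_0>0$, independent of $R\geq5$ and of $\mathbf k$, such that $\int_{\mathcal B_R}|\psi|^2\ge c_0\Delta^{-1}\log R$.*

*Proof.* The integral is a product over $\tau$. Consider one factor. Let $y_1,\dots,y_g$ be the eigenvalues of $CC^*$. In Cartan coordinates the radial part of Haar measure is a constant times $\prod_{i<j}|y_i-y_j|\,dy$. By Schur orthogonality, the factor is a constant times
$$\frac1{(\dim\rho_{\kappa_\tau})^2}\int_{[0,R]^g}\operatorname{tr}\rho_{\kappa_\tau}\big(\operatorname{diag}(1+y_i)^{-1}\big)\prod_{i<j}|y_i-y_j|\,dy.$$

Let $s$ and $n_j$ be as in the definition of $N_\tau$. Put $n=g-s$ and $e=\binom n2-\sum\binom{n_j}2$. If $\tau\notin I$, put $k_\tau=1$. Let $V'$ be the $\mathrm{GL}_n$-submodule generated by the highest weight vector. Weyl's dimension formula gives
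$$\dim V'\asymp k_\tau^e,\qquad\dim\rho_{\kappa_\tau}\asymp k_\tau^{e+ns}.$$

Restrict the integral to $y_1,\dots,y_n\in[0,1/k_\tau]$. If $s\geq1$, also require $y_{n+1},\dots,y_{g-1}\in[2,3]$ and $y_g\in[4,R]$. The weights of $V'$ have first $n$ entries $O(k_\tau)$, and their last $s$ entries equal those of $\mu_\tau$. So for $s\ge1$ the trace is $\gg k_\tau^e\,y_g^{-\mu_{\tau,g}}$ on this region.

Since $e+2ns+n(n+1)/2=N_\tau$, the factor is
$$\gg k_\tau^{-N_\tau}\int_4^Ry^{g-1-\mu_{\tau,g}}\,dy.$$
For $s=0$ the same bound holds with the last integral omitted. The integral is always $\gg1$, and at $\tau_0$ it is $\gg\log R$. ∎

### 5.2. The cusps

We recall reduction theory [Bo]. There are a finite set $\Xi\subset\mathrm{Sp}_{2g}(F)$ and a Siegel set $\mathfrak S=\omega_0A_tK$ with $G=\Gamma\Xi\mathfrak S$. Here $\omega_0$ is a compact subset of a minimal rational parabolic subgroup. The set $A_t$ consists of the elements of the connected split torus, of rank $g$, with $\alpha(a)\ge t$ for all simple roots $\alpha$. One has $\mathfrak S\subset A_tQ_0$ for a compact set $Q_0$, because the sets $a^{-1}\omega_0a$ are uniformly bounded for $a\in A_t$. Any rational translate of a Siegel set maps to $X$ with fibres of bounded size.

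For $T\ge2$, let $X_T\subset X$ be the image of the part of $\Xi\mathfrak S$ where all $\alpha(a)\le T$.

**Lemma 5.3.** *We have $\|\phi_f\|_{L^2(X\setminus X_T)}\ll kT^{-1}\|\phi_f\|$.*

*Proof.* Fix $\xi\in\Xi$ and a simple root $\alpha$. Let $\mathfrak S_\alpha$ be the part of $\mathfrak S$ where $\alpha(a)>T$. Let $U$ be the unipotent radical of the corresponding maximal parabolic, and let $\omega_U$ be a bounded fundamental domain for $(\xi^{-1}\Gamma\xi\cap U)\backslash U$.

For $x\in\omega_U^{-1}\mathfrak S_\alpha$, the restriction of $\operatorname{Ad}(x^{-1})$ to $\operatorname{Lie}U$ has norm $O(1/T)$. The function $u\mapsto\phi_f(\xi ux)$ has mean zero by cuspidality. The Poincaré inequality on the compact nilmanifold therefore gives
$$\int_{\omega_U}|\phi_f(\xi ux)|^2du\ll T^{-2}\sum_Y\int_{\omega_U}|Y\phi_f(\xi ux)|^2du,$$
where $Y$ runs over a basis of $\mathfrak g$.

Integrate over $x\in\omega_U^{-1}\mathfrak S_\alpha$. The left side is then at least $\operatorname{vol}(\omega_U)\int_{\xi\mathfrak S_\alpha}|\phi_f|^2$. The right side is $\ll T^{-2}\sum_Y\|Y\phi_f\|^2$, because $\omega_U\omega_U^{-1}\mathfrak S$ lies in a Siegel set. Now use (6), and sum over $\xi$ and $\alpha$. ∎

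For $Q\subset G$ and $x\in X$, put $n_Q(x)=\#\{\gamma\in\Gamma:x^{-1}\gamma x\in Q\}$. For fixed compact sets $Q_1,Q_2$ we have
$$\int_{X_TQ_1}n_{Q_2}(x)\,dx\ll(\log T)^g.\tag{7}$$
Indeed, $X_TQ_1$ is covered by the images of $O((\log T)^g)$ translates $x_0Q'$ of a fixed compact set $Q'$. For $x\in x_0Q'$ we have $n_{Q_2}(x)\le\sum_\gamma 1_{x_0Q'Q_2}(\gamma x)$. The integral of the right side over $X$ is $\operatorname{vol}(Q'Q_2)$.

**Lemma 5.4.** *Let $Q\subset G$ be compact, let $\sigma\in\Sigma$, and let $0\ne H\in\mathfrak g_\sigma$. Put*
$$Q(\eta)=\{b\in Q:\|\operatorname{Ad}(b_\sigma)H-H\|\le\eta^2\}.$$
*There is $\theta>0$ such that, for all sufficiently small $\eta>0$ and all $T\geq2$,*
$$\int_{X_T}n_{Q(\eta)}(x)\,dx\le\operatorname{vol}X+O\big(\eta^\theta(\log T)^g\big).$$

*Proof.* The identity contributes at most $\operatorname{vol}X$. We bound the contribution of $\gamma\ne1$.

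The Lie algebra $\mathfrak g_\sigma$ is simple, and $G_\sigma$ is generated by unipotent one-parameter subgroups. A suitable product of such subgroups therefore gives a polynomial map $h:[0,1]^l\to G_\sigma$ for which the vectors $\operatorname{Ad}(h(u))H$ span $\mathfrak g_\sigma$.

Substitute $x=yh(u)$ and average over $u$. For suitable fixed compact sets $Q_1,Q_2$, the contribution is at most
$$\int_{X_TQ_1}\ \sum_{\substack{\gamma\ne1\\ b=y^{-1}\gamma y\in Q_2}}\operatorname{vol}\big\{u:\|(\operatorname{Ad}b_\sigma-1)\operatorname{Ad}(h(u))H\|\le c_1\eta^2\big\}\,dy,$$
where $c_1$ is a constant.

*Terms with $\|\operatorname{Ad}b_\sigma-1\|>\eta$.* The vector inside the norm is a polynomial in $u$ of bounded degree, with supremum $\gg\eta$. The Remez inequality [BG] says that a nonzero polynomial $P$ of degree at most $n$ on $[0,1]^l$ satisfies
$$\operatorname{vol}\{|P|\le\varepsilon\sup|P|\}\ll_l\varepsilon^{1/n}.$$
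So each such term is $O(\eta^{1/n})$. By (7) they contribute $O(\eta^{1/n}(\log T)^g)$.

*Terms with $\|\operatorname{Ad}b_\sigma-1\|\le\eta$.* Here $b_\sigma=\pm1+O(\eta)$. The characteristic polynomial of $\gamma$ has coefficients in $\mathcal O_F$ that are bounded at every real place, so it lies in a fixed finite set. For small $\eta$, all eigenvalues of $\gamma$ are therefore $\pm1$. By neatness $\gamma$ is unipotent. Thus $\log b$ has size $O(\eta)$ at $\sigma$ and size $O(1)$ at the other places.

By Minkowski's theorem, choose $0\ne a\in(2g)!\,\mathcal O_F$ with
$$|\sigma(a)|\ll\eta^{1/d-1},\qquad|\tau(a)|\ll\eta^{1/d}\quad(\tau\ne\sigma).$$
The map
$$\gamma\longmapsto\gamma^a=\exp(a\log\gamma)=\sum_{j<2g}\binom aj(\gamma-1)^j$$
is injective on the unipotent elements of $\Gamma$ and takes values in $\Gamma$. So the terms under consideration inject into the set of elements of norm $O(\eta^{1/d})$ in
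$$\mathcal N_y=\{\log(y^{-1}\gamma y):1\ne\gamma\in\Gamma\text{ unipotent}\}.$$

Since $\Gamma$ is discrete, each ray from the origin meets $\mathcal N_y$ either in the empty set or in the positive integer multiples of one vector. Hence, for $\varepsilon\le1$, the number of elements of norm at most $\varepsilon$ is at most $2\varepsilon$ times the number of norm at most $1$. The number of our terms is therefore $\ll\eta^{1/d}n_{Q_3}(y)$, where $Q_3$ is the exponential of the closed unit ball. Apply (7) again. ∎

### 5.3. Proof of Proposition 5.1

Fix $R\ge5$ and let $k\to\infty$. Implied constants may now depend on $R$. Put
$$\Omega=\{h\in\mathcal B_R:|\psi(h)|\ge\Delta^{-1}\},\qquad J=\int_\Omega|\psi|^2.$$
The rest of $\mathcal B_R$ contributes $O(\Delta^{-2})$ to the integral in Lemma 5.2. So for large $k$,
$$J\ge\tfrac12c_0\Delta^{-1}\log R.\tag{8}$$

We first show that $\Omega$ is thin. Choose $\sigma\in I$ with $k_\sigma=k$, and $i$ with $\lambda_{\sigma,i}>\lambda_{\sigma,i+1}$. There are only finitely many possibilities for $(\sigma,i)$. By (4), every $h\in\Omega$ satisfies $|m_i(D_\sigma^{-1})|^k\ge\Delta^{-1}$, and hence
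$$1-|m_i(D_\sigma^{-1})|^2\ll\frac{\log k}{k}.$$

Let $\Pi=\operatorname{diag}(1_i,0_{g-i})$ and $H=\sqrt{-1}\operatorname{diag}(-\Pi,\Pi)\in\mathfrak g_\sigma$. Suppose $|m_i(D_\sigma^{-1})|=1$. Then the upper left $i\times i$ block of the contraction $D_\sigma^{-1}$ is unitary, so $D_\sigma$ is block diagonal. By (3), $\Pi C_\sigma=C_\sigma\Pi=0$. Thus $h_\sigma$ commutes with $H$.

The Łojasiewicz inequality [BCR, §2.6] concerns continuous semialgebraic functions $f_1,f_2$ on a compact semialgebraic set. It says that if $f_2$ vanishes wherever $f_1$ does, then $|f_2|^n\ll|f_1|$ for some $n$. Apply it on $\mathcal B_R$ to
$$f_1=1-|m_i(D_\sigma^{-1})|^2,\qquad f_2=\|\operatorname{Ad}(h_\sigma)H-H\|.$$
We obtain $\beta>0$ such that $\Omega\Omega^{-1}\subset Q(k^{-\beta})$ for large $k$, where $Q=\mathcal B_R\mathcal B_R^{-1}$. Take $T=\Delta^3$, so that $\log T\ll\log k$. For large $k$, Lemma 5.4 gives
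$$\int_{X_T}n_{\Omega\Omega^{-1}}(x)\,dx\le2\operatorname{vol}X.\tag{9}$$

Let $\phi_1,\dots,\phi_m$ be an orthonormal basis of $\{\phi_f:f\in S_\kappa(\Gamma)\}$. Put $\chi=\bar\psi\,1_\Omega$ and
$$\phi_j'(x)=\int_G\chi(h)\phi_j(xh)\,dh=\int_X\sum_\gamma\chi(x^{-1}\gamma y)\,\phi_j(y)\,dy.$$
For each $y$, the sum has at most $n_{\Omega\Omega^{-1}}(x)$ nonzero terms. Bessel's inequality and Cauchy–Schwarz therefore give
$$\sum_j|\phi_j'(x)|^2\le J\,n_{\Omega\Omega^{-1}}(x).\tag{10}$$

On the other hand, $\langle\phi_j',\phi_j\rangle=J$ by (5), and $\|\phi_j'\|\le\operatorname{vol}\mathcal B_R$. Lemma 5.3 then gives
$$J\le\|\phi_j'\|_{L^2(X_T)}+O(\Delta^{-2}).$$
By (8), $\|\phi'_j\|_{L^2(X_T)}\ge J/2$ for large $k$. Integrating (10) over $X_T$ and using (9), we obtain $mJ^2/4\le2J\operatorname{vol}X$. With (8) this gives
$$\limsup_{k\to\infty}\frac{\dim S_\kappa(\Gamma)}{\Delta}\le\frac{16\operatorname{vol}X}{c_0\log R}.$$
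Since $R$ is arbitrary, the proposition follows. ∎

## 6. Proof of Theorem 3

By Proposition 4.2,
$$\frac{\dim S_{\kappa(\mathbf k)}(\Gamma)}{\Delta(\mathbf k)}=c(\mathbf k)+O(1/k_{\min}),$$
where $c$ takes finitely many values. By Proposition 5.1, the left side tends to $0$ as $k_{\min}\to\infty$. Hence there is $k_0$ such that $c(\mathbf k)=0$ whenever $k_{\min}\ge k_0$, which proves the theorem in that range.

When $k_{\min}<k_0$, the same formula gives $\dim S_{\kappa(\mathbf k)}(\Gamma)\ll\Delta(\mathbf k)\le k_0\Delta(\mathbf k)/k_{\min}$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
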